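\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{tikz-cd}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}
\newtheorem{ex}[equation]{Example}

\newcommand{\MacP}{\mathrm{MacP}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\esd}{esd}
\DeclareMathOperator{\Ind}{Ind}

\begin{document}
\title{Stability for the MacPhersonian via edgewise subdivision}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the MacPhersonian is homotopically stable in both rank and corank, in exactly the range in which the real Grassmannian is, and that the comparison map between the two is always $4$-connected.
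\end{abstract}

\maketitle

\section{Introduction}

The MacPhersonian $\MacP(r,n)$ is the poset of oriented matroids of rank $r$ on $n$ elements. It comes from MacPherson's theory of combinatorial differential manifolds \cite{MacPherson}, where it takes the place of the Grassmannian $\Gr(r,n)$ of $r$-planes in $\bR^n$. There is a comparison map $\mu\colon\Gr(r,n)\to\MacP(r,n)$, and the MacPhersonian conjecture asserts that it is a homotopy equivalence \cite{MZ}. A published proof by Biss was later withdrawn \cite{Biss}.

Work of Babson \cite{Babson} and Dobbins \cite{Dobbins} concerns ranks at most three. In arbitrary rank, Anderson \cite{Anderson} proved that $\mu$ is bijective on $\pi_1$ and surjective on $\pi_2$, and Anderson and Davis \cite{AD} proved that it is surjective on mod $2$ cohomology. Anderson also showed that $\pi_d\MacP(r,n)$ is independent of $n$ once $n>r(d+2)$. For Grassmannians, $n-r>d$ is enough. The difference matters because Anderson's bound grows with the rank. It does not say whether $\pi_d\MacP(r,\infty)$ stabilizes as $r$ grows, and so whether oriented matroids have a stable range at all in the sense that vector bundles do.

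In this note we solve this stability problem, with the optimal range, and we prove further cases of the conjecture. The following is Theorem~\ref{main}.

\begin{thm*}
The inclusion $\MacP(r,n)\to\MacP(r,n+1)$ is $(n-r)$-connected, and the inclusion $\MacP(r,n)\to\MacP(r+1,n+1)$ is $r$-connected. Moreover, $\mu\colon\Gr(r,n)\to\MacP(r,n)$ is $4$-connected for all $r$ and $n$.
\end{thm*}

It follows that $\MacP(\infty,\infty)$ is an infinite loop space with finitely generated homotopy groups, and that its third homotopy group vanishes. To our knowledge, both the stable ranges and the results on $\pi_3$ and $\pi_4$ are new. We neither prove nor disprove the full conjecture.

Our method resembles the proof of the edgewise subdivision criterion of Bergner, Osorno, Ozornova, Rovelli, and Scheimbauer \cite{BOORS}. Subdivision replaces each vertex by a covariant and a contravariant copy. They use this extra room to write an arbitrary $2$-Segal map as a retract of a Segal map of the subdivision. We write the stabilization map as a retract of a map whose fibers are edgewise subdivisions. Here one copy records elements to be deleted and the other records elements to be duplicated. The use of highly connected complexes to prove stability goes back to Quillen, and the total complex in our proof of the last statement is modeled on FI-homology \cite{CE}.

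We give the background in the next section, prove the theorem in the one after, and end with examples, including the sharpness of the stable ranges.

\section{The main theorem}

We begin with the two constructions that we need, edgewise subdivision of posets and the MacPhersonian. A map is \emph{$k$-connected} if it is bijective on $\pi_d$ for $d<k$ and surjective on $\pi_k$. Topological statements about a poset $A$ refer to its order complex $|A|$. Recall that order-preserving maps $f,g$ with $f\leq g$ are homotopic, by a homotopy which is stationary on any subposet where they agree.

\begin{defn}
The \emph{edgewise subdivision} $\esd(A)$ of a poset $A$ is the set of pairs $a_0\leq a_1$ in $A$, where
\[(a_0,a_1)\leq(a_0',a_1')\quad\text{if}\quad a_0\leq a_0'\leq a_1'\leq a_1.\]
\end{defn}

The nerve of $\esd(A)$ is the edgewise subdivision of the nerve of $A$, so $|\esd(A)|$ is homeomorphic to $|A|$ by \cite[Appendix 1]{Segal}. Our order is opposite to the one in \cite{BOORS}.

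Our reference for oriented matroids is \cite{OM}. An \emph{oriented matroid} $M$ of rank $r$ on a finite set $E$ is a pair $\pm\chi$, where $\chi$ is a \emph{chirotope}: a nonzero alternating function $E^r\to\{-,0,+\}$ satisfying the signed Grassmann--Pl\"ucker relations. Its \emph{bases} are the $r$-element sets on which $\chi$ is nonzero, and its \emph{corank} is $|E|-r$. We use two ways of making new chirotopes from $\chi$, each valid as long as the result is not identically zero.
\begin{itemize}
\item Given $D\subseteq E$, we may set $\chi$ to zero on every tuple that meets $D$. This turns the elements of $D$ into loops.
\item Given $f\colon E\to E$, we may form $\chi(f(-),\dots,f(-))$. This makes each element $e$ a parallel copy of $f(e)$.
\end{itemize}
The bases of the dual $M^*$ are the complements of the bases of $M$. A set is \emph{coindependent} if it is independent in $M^*$, that is, if it is disjoint from some basis of $M$.

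\begin{defn}
The \emph{MacPhersonian} $\MacP(r,E)$ is the set of oriented matroids of rank $r$ on $E$, where $N\leq M$ if a chirotope of $N$ is obtained from a chirotope of $M$ by changing some values to zero. We write $\MacP(r,n)$ when $|E|=n$.
\end{defn}

Adjoining a loop gives an inclusion $\MacP(r,n)\to\MacP(r,n+1)$, and adjoining a coloop gives an inclusion $\MacP(r,n)\to\MacP(r+1,n+1)$. Duality is an isomorphism $\MacP(r,n)\cong\MacP(n-r,n)$ which exchanges the two. We write $\MacP(r,\infty)$ for the union along the first inclusions, and $\MacP(\infty,\infty)$ for the union along both.

\begin{ex}\label{ex:mu}
The signs of the Pl\"ucker coordinates of an $r$-plane $W\subseteq\bR^E$ form an oriented matroid $\mu(W)$, and oriented matroids of this form are called \emph{realizable}. Topologize a finite poset $A$ by declaring the upper sets to be open. Then $\mu\colon\Gr(r,E)\to\MacP(r,E)$ is continuous. By a theorem of McCord \cite{McCord}, the map $|A|\to A$ that sends each open simplex to its largest vertex is a weak equivalence. Thus $\mu$ determines a homotopy class of maps to the order complex, which is the comparison map. It commutes with the two inclusions, and $\mu(W^\perp)=\mu(W)^*$.
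\end{ex}

\begin{ex}\label{ex:ind}
The independent sets of a matroid $L$ of rank $c$ form a simplicial complex $\Ind(L)$ of dimension $c-1$. It is shellable, and hence $(c-2)$-connected \cite{Bjorner}. So if $M$ has corank $c$, then the poset
\[J(M)=\esd\{D\subseteq E : D\text{ is nonempty and coindependent in }M\}\]
is $(c-2)$-connected. If $N\leq M$, then each basis of $N$ is a basis of $M$, so that $J(N)\subseteq J(M)$.
\end{ex}

We can now state the main result.

\begin{thm}\label{main}
Let $0\leq r\leq n$.
\begin{enumerate}
\item The inclusion $\MacP(r,n)\to\MacP(r,n+1)$ is $(n-r)$-connected, and the inclusion $\MacP(r,n)\to\MacP(r+1,n+1)$ is $r$-connected.
\item The map $\mu\colon\Gr(r,n)\to\MacP(r,n)$ is $4$-connected.
\end{enumerate}
\end{thm}

The corresponding inclusions of Grassmannians have the connectivities in (1), as one sees from Schubert cells. Comparing the two families gives the second statement of the following corollary, which reduces the conjecture in any given range of degrees to finitely many cases.

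\begin{cor}\label{cor:finite}
The map $\MacP(r,n)\to\MacP(\infty,\infty)$ is $\min(r,n-r)$-connected. For each $d$, the map $\mu$ is $d$-connected for all $r$ and $n$ if and only if it is $d$-connected whenever $r\leq d$ and $n-r\leq d$.
\end{cor}

\section{Proof of the main theorem}

We start with stability. The plan is to assemble the posets $J(M)$ into a highly connected map, and to show that the inclusion is a retract of this map.

\begin{proof}[Proof of Theorem~\ref{main}(1)]
By duality, we need only treat the first inclusion. Let $E$ have $n+1$ elements, fix $x\in E$, and put $c=n+1-r$. Let $P=\MacP(r,E)$, and let $i\colon P_0\to P$ be the inclusion of the oriented matroids in which $x$ is a loop. We must show that $i$ is $(c-1)$-connected.

Let $T$ be the poset of triples $(M,D_0,D_1)$ with $M\in P$ and $(D_0,D_1)\in J(M)$. Explicitly, $\emptyset\neq D_0\subseteq D_1$, the set $D_1$ is coindependent in $M$, and
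\[(M,D_0,D_1)\leq(M',D_0',D_1')\quad\text{if}\quad M\leq M'\ \text{ and }\ D_0\subseteq D_0'\subseteq D_1'\subseteq D_1.\]
This is the Grothendieck construction of $J$. By Thomason's theorem \cite{Thomason}, the projection $p\colon T\to P$ is equivalent to the homotopy colimit over $P$ of the maps $|J(M)|\to *$. Each of these is $(c-1)$-connected by Example~\ref{ex:ind}, and therefore so is $p$.

We now define three maps $a,b,g\colon T\to P$. Given $t=(M,D_0,D_1)$, choose a chirotope $\chi$ of $M$, and let $f\colon E\to E$ send $D_0$ to $x$ and fix all other elements. For a tuple $\mathbf e\in E^r$, put
\begin{align*}
\chi_a(\mathbf e)&=\begin{cases}\chi(\mathbf e)&\text{if $\mathbf e$ avoids }D_1,\\0&\text{otherwise,}\end{cases}\\
\chi_b(\mathbf e)&=\chi_a(f(\mathbf e)),\\
\chi_g(\mathbf e)&=\begin{cases}\chi_b(\mathbf e)&\text{if $\mathbf e$ avoids }x,\\0&\text{otherwise.}\end{cases}
\end{align*}
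In words, we turn $D_1$ into loops, then place copies of $x$ on $D_0$, and finally turn $x$ into a loop.

These functions are nonzero. For $\chi_a$, this holds because $D_1$ is coindependent. If $\chi_a(\mathbf e)\neq0$, then $\mathbf e$ avoids $D_0$, so $\chi_b(\mathbf e)=\chi_a(\mathbf e)$. If this $\mathbf e$ avoids $x$, then $\chi_g(\mathbf e)\neq0$. If it contains $x$, then $x\notin D_1$, and replacing $x$ by an element of the nonempty set $D_0$ gives a tuple on which $\chi_g$ is nonzero. We thus obtain oriented matroids $a(t),b(t)\in P$ and $g(t)\in P_0$, and they satisfy
\begin{equation}\label{zigzag}
p(t)\ \geq\ a(t)\ \leq\ b(t)\ \geq\ g(t).
\end{equation}

Next we check that the three maps preserve order. Let $t\leq t'$, and choose $\chi'$ to agree with $\chi$ wherever $\chi$ is nonzero. Since $D_1'\subseteq D_1$, we have $a(t)\leq a(t')$. Suppose that $\chi_b(\mathbf e)\neq0$, so that $f(\mathbf e)$ avoids $D_1$. Then each entry of $\mathbf e$ lies either outside $D_1$, and hence outside $D_0'$, or in $D_0$, and hence in $D_0'$. In both cases $f$ and $f'$ agree on it. So $f'(\mathbf e)=f(\mathbf e)$, this tuple avoids $D_1'$, and
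\[\chi'_b(\mathbf e)=\chi'(f(\mathbf e))=\chi(f(\mathbf e))=\chi_b(\mathbf e).\]
Thus $b(t)\leq b(t')$, and it follows that $g(t)\leq g(t')$.

Finally, define $s\colon P_0\to T$ by $s(M)=(M,\{x\},\{x\})$. For $t=s(M)$, all four terms of \eqref{zigzag} equal $M$. Hence in the diagram
\[
\begin{tikzcd}
P_0\arrow[r,"s"]\arrow[d,"i"']&T\arrow[r,"g"]\arrow[d,"p"]&P_0\arrow[d,"i"]\\
P\arrow[r,equal]&P\arrow[r,equal]&P
\end{tikzcd}
\]
the top row composes to the identity and the left square commutes. By \eqref{zigzag}, the right square commutes up to a homotopy which is stationary on $s(P_0)$. So $i$ is a retract of $p$. The equation $i_*g_*=p_*$ shows that $i$ is surjective on $\pi_d$ for $d\leq c-1$. Since $s_*$ is injective, the equation $i_*=p_*s_*$ shows that $i$ is injective on $\pi_d$ for $d\leq c-2$.
\end{proof}

\begin{rmk}
The subdivision cannot be omitted. Deleting a larger set gives a smaller oriented matroid, whereas placing copies of $x$ on a larger set gives a larger one. With a single set $D$ in both roles, the map $b$ would not preserve order in either direction.
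\end{rmk}

For the second part we remove loops and coloops at the same time. We therefore work with pairs $(C,D)$ of disjoint subsets of $E$, or equivalently with the elements $C\subseteq E\setminus D$ of the edgewise subdivision of the Boolean lattice. For an oriented matroid $N$ on $E$, let
\[K(N)=\{(C,D) : C\subseteq B\subseteq E\setminus D\text{ for some basis $B$ of }N\}.\]
This is a simplicial complex with vertices in $E\sqcup E$. Let $F(N)$ be its augmented integral chain complex, graded so that $(C,D)$ has degree $|C|+|D|$. We also consider the open set
\[\Phi(N)=\{W\in\Gr(r,E):\mu(W)\geq N\},\]
and we let $R(N)$ be the mapping cone of the augmentation $C_*(\Phi(N))\to\bZ$ on singular chains.

Write $\varphi(N)$ and $\kappa(N)$ for the lowest degrees in which $F(N)$ and $R(N)$ have nonzero homology, with value $\infty$ for an acyclic complex. So $\kappa(N)\geq0$ always, $\kappa(N)\geq1$ if $\Phi(N)$ is nonempty, and $\kappa(N)=\infty$ if $\Phi(N)$ is contractible. Call $N$ \emph{reduced} if neither $N$ nor $N^*$ has a loop or a parallel pair.

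\begin{lem}\label{lem:phi}
If $N$ has rank $r$ and corank $c$, then $\varphi(N)\geq\max(r,c)$. If $N$ is reduced and $r=c\geq2$, then $\varphi(N)\geq c+1$.
\end{lem}

\begin{proof}
For a matroid $L$, let $I(L)$ be the augmented chain complex of $\Ind(L)$, with $D$ in degree $|D|$. By Example~\ref{ex:ind}, its homology is concentrated in the degree equal to the rank of $L$, where it is a group of cycles $Z(L)$.

Filter $F(N)$ by $|C|$. For a fixed independent set $C$, the pair $(C,D)$ lies in $K(N)$ exactly when $D$ is independent in $N^*\setminus C$, and this matroid has rank $c$. Hence $H_dF(N)=0$ for $d<c$, and
\begin{equation}\label{coker}
H_cF(N)=Z(N^*)\Big/\sum_e Z(N^*\setminus e),
\end{equation}
where $e$ runs over the nonloops of $N$. Since $K(N)\cong K(N^*)$, the first statement follows.

For the second, we claim that for any matroid $L$ of rank $c$, the group $Z(L)$ is generated by the subgroups $Z(L|S)$, where $S$ is a spanning set with $|S|\leq2c$ that contains a parallel pair if $|S|=2c>0$.

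We use induction on the number of elements. If $c=0$, take $S=\emptyset$. If $L$ has a coloop, then $\Ind(L)$ is a cone and $Z(L)=0$. Otherwise, choose a nonloop $e$. The quotient $I(L)/I(L\setminus e)$ is a shift of $I(L/e)$, and $L\setminus e$ has rank $c$. So there is an exact sequence
\begin{equation}\label{ses}
0\to Z(L\setminus e)\to Z(L)\to Z(L/e)\to0.
\end{equation}
The inductive hypothesis accounts for $Z(L\setminus e)$. It remains to lift $Z((L/e)|S)$ for each set $S$ that the hypothesis provides for $L/e$. Such a set has $|S|\leq2c-2$, and $S\cup\{e\}$ spans $L$.

If $S$ spans $L$, put $S'=S\cup\{e\}$. If it does not, choose $e'\neq e$ outside the closure of $S$, which is possible as $e$ is not a coloop, and put $S'=S\cup\{e,e'\}$. In both cases $e$ is not a coloop of $L|S'$. So \eqref{ses}, applied to $L|S'$, lifts $Z((L/e)|S)$ to $Z(L|S')$. We have $|S'|\leq2c$, with equality only if $S$ does not span $L$ and $|S|=2c-2$. In that case $e$ is outside the closure of $S$, so $L|S=(L/e)|S$. If $c\geq2$, this matroid contains a parallel pair, and if $c=1$, then $\{e,e'\}$ is one. This proves the claim.

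Now let $N$ be reduced with $r=c\geq 2$. Then $N^*$ has $2c$ elements and no parallel pair, so each set $S$ in the claim omits some element $e$. Since $N$ has no loops, the group \eqref{coker} vanishes.
\end{proof}

\begin{lem}\label{lem:kappa}
Let $N$ have rank $r$, corank $c$, and $n$ elements.
\begin{enumerate}
\item If $\min(r,c)\leq2$, or if $n=6$ and $N$ is not reduced, then $\kappa(N)=\infty$.
\item If $n\leq7$, or if $n=8$ and $N$ is not reduced, then $\kappa(N)\geq1$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $e$ is a loop of $N$ or is parallel to another element $e'$. Forgetting the coordinate $e$ defines a map $\Phi(N)\to\Phi(N\setminus e)$. Its fiber over $W$ consists of the linear functionals on $W$ that satisfy one strict linear inequality for each basis of $N$ containing $e$. The fibers are therefore convex subsets of the fibers of a vector bundle. There is a continuous section, given by zero if $e$ is a loop, and otherwise by the coordinate $e'$ with the appropriate sign. Hence $\Phi(N)\simeq\Phi(N\setminus e)$.

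Orthogonal complement identifies $\Phi(N)$ with $\Phi(N^*)$. So whenever $N$ is not reduced, we have $\Phi(N)\simeq\Phi(N')$ for some $N'$ with $n-1$ elements.

For $r\leq2$, we may assume by the first paragraph that $N$ has no loops or parallel pairs. If $r\leq1$, then $\Phi(N)$ is a point. If $r=2$, then after relabeling and changing signs, $\Phi(N)$ is the space of configurations consisting of $(1,0)$, then $n-2$ vectors of increasing slope in the open positive quadrant, and then $(0,1)$. This space is contractible. The case $c\leq2$ is dual, and $n=5$ forces $\min(r,c)\leq2$. This proves (1).

Every oriented matroid of rank three on at most eight elements is realizable, by a theorem of Goodman and Pollack \cite{GP}. By duality and (1), the set $\Phi(N)$ is then nonempty whenever $n\leq7$, and (2) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(2)]
We argue by induction on $n=|E|$, for all ranks at once. The case $n=0$ is trivial. Put $P=\MacP(r,E)$ and $c=n-r$, and let $\cL$ be a local system of abelian groups on $P$. We first show that the relative homology of $\mu$ with coefficients in $\cL$ vanishes in degrees at most four.

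For an upper set $O\subseteq P$, form the complex
\[R(O)=\bigoplus_{N_0<\dots<N_j\text{ in }O}R(N_j)\otimes\cL_{N_0}\,[j],\]
where $[j]$ raises degrees by $j$. Its differential is the sum of the internal one and the simplicial one.

This complex computes the relative homology of $\mu^{-1}(O)\to O$. Indeed, let $Y$ be the homotopy colimit of the spaces $\Phi(N)$ over $N\in O^{\mathrm{op}}$. For each $W\in\mu^{-1}(O)$, the poset of those $N\in O$ with $W\in\Phi(N)$ has the largest element $\mu(W)$. So $Y\to\mu^{-1}(O)$ is a weak equivalence by \cite[Theorem A.3.1]{Lurie}. The composites $Y\to\mu^{-1}(O)\to O$ and $Y\to|O|\to O$ are pointwise comparable, and hence homotopic. Finally, $R(O)$ is the standard chain model for the mapping cone of $Y\to|O|$.

For disjoint subsets $C,D\subseteq E$, consider the upper set
\[O_{C,D}=\{M\in P:(C,D)\in K(M)\}.\]
Suppose that it is nonempty. It contains a copy of $\MacP(r-|C|,E\setminus(C\cup D))$, consisting of those $M$ in which $C$ consists of coloops and $D$ of loops. Given $M\in O_{C,D}$, set its chirotope to zero except on the bases $B$ with $C\subseteq B\subseteq E\setminus D$. The result is the minor $M/C\setminus D$ with these coloops and loops adjoined. This operation is an order-preserving retraction onto the smaller MacPhersonian and lies below the identity, so it is a homotopy equivalence.

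Similarly, multiply the Pl\"ucker coordinate of each $B$ by $u^{|C\setminus B|+|B\cap D|}$, for $0\leq u\leq1$. For $u>0$ this is induced by a rescaling of the coordinates of $\bR^E$. It gives a deformation retraction of $\mu^{-1}(O_{C,D})$ onto the corresponding smaller Grassmannian. The inductive hypothesis therefore gives
\begin{equation}\label{smaller}
H_qR(O_{C,D})=0\quad\text{for }q\leq4\text{ and }(C,D)\neq(\emptyset,\emptyset).
\end{equation}

Removing an element from $C$ or $D$ enlarges $O_{C,D}$. Using these inclusions, with the usual simplicial signs, we form the total complex
\[\mathrm{Tot}=\bigoplus_{(C,D)}R(O_{C,D})\,[\,|C|+|D|\,].\]
It contains $R(P)=R(O_{\emptyset,\emptyset})$ as a subcomplex. By \eqref{smaller}, the quotient has no homology in degrees at most five. Hence $H_qR(P)\cong H_q(\mathrm{Tot})$ for $q\leq4$.

On the other hand, we can filter $\mathrm{Tot}$ by $j$. A chain $N_0<\dots<N_j$ lies in $O_{C,D}$ exactly when $(C,D)\in K(N_0)$. So the associated graded complex is
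\[\bigoplus_{N_0<\dots<N_j}F(N_0)\otimes R(N_j)\otimes\cL_{N_0}\,[j].\]
The complexes $F(N_0)$ and $R(N_j)$ are free. By the K\"unneth theorem, it is enough to show that every chain satisfies
\begin{equation}\label{five}
\varphi(N_0)+\kappa(N_j)+j\geq5.
\end{equation}
This follows from Lemma~\ref{lem:phi} if $\max(r,c)\geq5$, and from Lemma~\ref{lem:kappa} if $\min(r,c)\leq2$. In the remaining cases, the two lemmas give the following lower bounds.
\[
\begin{array}{l|l|ccc}
(r,c)&\text{chain}&\varphi(N_0)&\kappa(N_j)&j\\\hline
(3,4),\ (4,3)&\text{any}&4&1&0\\
(3,3)&j\geq1&3&1&1\\
(3,3)&j=0,\ N_0\text{ reduced}&4&1&0\\
(3,3)&j=0,\ N_0\text{ not reduced}&3&\infty&0\\
(4,4)&j\geq1&4&0&1\\
(4,4)&j=0,\ N_0\text{ reduced}&5&0&0\\
(4,4)&j=0,\ N_0\text{ not reduced}&4&1&0
\end{array}
\]
Thus \eqref{five} holds, and $H_qR(P)=0$ for $q\leq4$ and every $\cL$.

Taking $\cL=\bZ$ shows that $P$ is connected. Now take $\cL=\bZ[\pi_1P]$. Vanishing in degree one shows that $\mu$ is surjective on $\pi_1$, and vanishing in degree two shows that the kernel is perfect. The fundamental group of a Grassmannian is cyclic, so the kernel is trivial. The relative Hurewicz theorem, applied to universal covers, now shows that $\mu$ is $4$-connected.
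\end{proof}

\section{Further examples}

We first show that the stable ranges are optimal, and then draw some consequences. The last two examples indicate the limits of the argument.

\begin{ex}
Anderson and Davis \cite{AD} construct Stiefel--Whitney classes $w_k\in H^k(\MacP(r,n);\bZ/2)$. These pull back along $\mu$ to the usual classes, vanish for $k>r$, and are compatible with adjoining a coloop. If $n>r$, the class $w_{r+1}$ is nonzero on $\Gr(r+1,n+1)$, and hence on $\MacP(r+1,n+1)$. It vanishes on $\MacP(r,n)$. So the second inclusion in Theorem~\ref{main}(1) is not $(r+1)$-connected. Dually, if $r>0$, the first is not $(n-r+1)$-connected.

The same classes show that $\mu$ is surjective on mod $2$ cohomology. By Theorem~\ref{main}(2), it is therefore bijective on mod $2$ cohomology in degrees at most four.
\end{ex}

\begin{ex}
Passing to the limit, the map $BO\to\MacP(\infty,\infty)$ is $4$-connected. So the first three homotopy groups of $\MacP(\infty,\infty)$ are
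\[\pi_1=\bZ/2,\qquad\pi_2=\bZ/2,\qquad\pi_3=0,\]
and $\pi_4$ is cyclic. By Corollary~\ref{cor:finite}, for $d\geq2$ we have
\[\pi_d\MacP(\infty,\infty)\cong\pi_d\MacP(d+1,2d+2).\]
The space on the right is a finite complex with finite fundamental group. Hence all of these groups are finitely generated, by Serre's theorem.

The space $\MacP(\infty,\infty)$ is also an infinite loop space. To see this, regard $E\mapsto\coprod_r\MacP(r,E)$ as a functor on finite sets and injections, by adjoining loops. Its Grothendieck construction is symmetric monoidal under direct sum. For fixed $r$, Theorem~\ref{main}(1) shows that injections between large sets induce highly connected maps. B\"okstedt's approximation lemma \cite[Lemma 2.2.2.2]{DGM} then identifies the classifying space of this category with $\coprod_r\MacP(r,\infty)$.

The telescope for the operation of adjoining a coloop is $\MacP(\infty,\infty)$. By the group completion theorem in the form of \cite{RW}, it maps acyclically to a component of the group completion, which is an infinite loop space. An acyclic map out of a space with abelian fundamental group is a weak equivalence.
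\end{ex}

\begin{ex}
Every operation on oriented matroids used in the proof of Theorem~\ref{main} preserves realizability. So both parts hold, with the same proofs, for the subposets of realizable oriented matroids. Although realization spaces can have arbitrary finite homotopy types by Mn\"ev's universality theorem \cite[\S8.6]{OM}, collapsing each of them to a point does not change $\pi_1$, $\pi_2$, or $\pi_3$ of the Grassmannian.
\end{ex}

\begin{ex}
For Grassmannians, stability can be proved one fiber at a time. The planes in $\Gr(r,n+1)$ that contain the last coordinate axis form a submanifold, whose complement retracts onto $\Gr(r,n)$ and whose normal spheres have dimension $n-r$. In the MacPhersonian, the analogue of the normal sphere at an oriented matroid $N$ of rank $r-1$ is the poset of nontrivial single-element extensions of $N^*$. Such posets can be disconnected \cite{MRG}, even when $N$ is realizable \cite{Liu}. Thus Theorem~\ref{main}(1) holds although its fiberwise version is false.
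\end{ex}

\begin{ex}
Let $N_0$ be a direct sum of four parallel pairs. Then $K(N_0)$ is a join of four complexes homotopy equivalent to $S^0$, so $\varphi(N_0)=4$. A chain $N_0<N_1$ with $\Phi(N_1)$ empty would give equality in \eqref{five}. Oriented matroids with $\Phi$ empty first occur in exactly this rank and corank, and we have not determined whether such terms contribute to homology. For this reason our argument does not decide whether $\mu$ is $5$-connected. By Corollary~\ref{cor:finite}, that question concerns only oriented matroids of rank and corank at most five.
\end{ex}

\begin{thebibliography}{99}

\bibitem{Anderson} L.~Anderson, \emph{Homotopy groups of the combinatorial Grassmannian}, Discrete Comput. Geom. \textbf{20} (1998).

\bibitem{AD} L.~Anderson and J.~F.~Davis, \emph{Mod 2 cohomology of combinatorial Grassmannians}, Selecta Math. (N.S.) \textbf{8} (2002).

\bibitem{Babson} E.~K.~Babson, \emph{A combinatorial flag space}, Ph.D. thesis, MIT, 1993.

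\bibitem{BOORS} J.~E.~Bergner, A.~M.~Osorno, V.~Ozornova, M.~Rovelli, and C.~I.~Scheimbauer, \emph{The edgewise subdivision criterion for $2$-Segal objects}, arXiv:1807.05069.

\bibitem{Biss} D.~K.~Biss, \emph{The homotopy type of the matroid Grassmannian}, Ann. of Math. \textbf{158} (2003); erratum, \textbf{170} (2009).

\bibitem{Bjorner} A.~Bj\"orner, \emph{The homology and shellability of matroids and geometric lattices}, in Matroid Applications, Cambridge University Press, 1992.

\bibitem{OM} A.~Bj\"orner, M.~Las Vergnas, B.~Sturmfels, N.~White, and G.~M.~Ziegler, \emph{Oriented matroids}, 2nd ed., Cambridge University Press, 1999.

\bibitem{CE} T.~Church and J.~S.~Ellenberg, \emph{Homology of FI-modules}, Geom. Topol. \textbf{21} (2017).

\bibitem{Dobbins} M.~G.~Dobbins, \emph{Grassmannians and pseudosphere arrangements}, J. \'Ec. polytech. Math. \textbf{8} (2021).

\bibitem{DGM} B.~I.~Dundas, T.~G.~Goodwillie, and R.~McCarthy, \emph{The local structure of algebraic K-theory}, Springer, 2013.

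\bibitem{GP} J.~E.~Goodman and R.~Pollack, \emph{Proof of Gr\"unbaum's conjecture on the stretchability of certain arrangements of pseudolines}, J. Combin. Theory Ser. A \textbf{29} (1980).

\bibitem{Liu} G.~Liu, \emph{A counterexample to the extension space conjecture for realizable oriented matroids}, J. Lond. Math. Soc. \textbf{101} (2020).

\bibitem{Lurie} J.~Lurie, \emph{Higher algebra}, 2017.

\bibitem{MacPherson} R.~MacPherson, \emph{Combinatorial differential manifolds}, in Topological Methods in Modern Mathematics, Publish or Perish, 1993.

\bibitem{McCord} M.~C.~McCord, \emph{Singular homology groups and homotopy groups of finite topological spaces}, Duke Math. J. \textbf{33} (1966).

\bibitem{MRG} N.~E.~Mn\"ev and J.~Richter-Gebert, \emph{Two constructions of oriented matroids with disconnected extension space}, Discrete Comput. Geom. \textbf{10} (1993).

\bibitem{MZ} N.~E.~Mn\"ev and G.~M.~Ziegler, \emph{Combinatorial models for the finite-dimensional Grassmannians}, Discrete Comput. Geom. \textbf{10} (1993).

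\bibitem{RW} O.~Randal-Williams, \emph{`Group-completion', local coefficient systems and perfection}, Q. J. Math. \textbf{64} (2013).

\bibitem{Segal} G.~Segal, \emph{Configuration-spaces and iterated loop-spaces}, Invent. Math. \textbf{21} (1973).

\bibitem{Thomason} R.~W.~Thomason, \emph{Homotopy colimits in the category of small categories}, Math. Proc. Cambridge Philos. Soc. \textbf{85} (1979).

\end{thebibliography}

\end{document}
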